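\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\sO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}

\title{On the Optimal Complexity of Nonconvex Stochastic Optimization\\ in the $\ell_1/\ell_\infty$ Setting in Every Dimension Above a Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For smooth nonconvex stochastic optimization in the $\ell_1/\ell_\infty$ setting, Xie, Bi and Liu find an $\epsilon$-stationary point with $\sO(L\Delta_f\sigma^2\epsilon^{-4}\log d)$ stochastic gradients, and with $\sO(L\Delta_f\sigma\epsilon^{-3}\log^2d)$ under mean-squared smoothness. Their lower bounds contain no logarithm and need a dimension polynomial in $1/\epsilon$. We determine both complexities up to absolute constants. For every $d\ge26$ and every $\epsilon$ below a constant multiple of $\min\{\sigma,\sqrt{L\Delta_f}\}$, they are
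\[
\Theta\big(L\Delta_f\sigma^2\epsilon^{-4}\log d\big)\qquad\text{and}\qquad\Theta\big((L\Delta_f\sigma\epsilon^{-3}+\sigma^2\epsilon^{-2})\log d\big).
\]
The lower bounds hold for all randomized algorithms, with no relation assumed between $d$ and $\epsilon$. The construction also shows that the $\epsilon^{-2}$ rate of gradient descent is optimal already in dimension $14$, even among randomized algorithms that see exact values and gradients.
\end{abstract}

\section{Introduction}

This paper concerns the stochastic optimization problem
\begin{equation}\label{eq:problem}
\min_{x\in X}\ f(x)\triangleq\E[F(x,\zeta)],
\end{equation}
where $X\subseteq\R^d$ is closed and convex, and $f$ is differentiable but need not be convex. The objective is accessed through an unbiased estimate $G(x,\zeta)$ of $\nabla f(x)$. Following Xie, Bi and Liu \cite{XBL}, we measure stationarity by the residual
\[
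r(x)\triangleq\inf\{\|\nabla f(x)+\nu\|_\infty:\nu\in\mathcal N_X(x)\},
\]
where $\mathcal N_X$ is the normal cone. For $X=\R^d$ the residual is $\|\nabla f(x)\|_\infty$.

\begin{definition}
A random point $\hat x\in X$ is \emph{$\epsilon$-stationary} if $\E[r(\hat x)]\le\epsilon$.
\end{definition}

Let $L$, $\Delta_f$ and $\sigma^2$ denote the smoothness constant, the initial gap and the variance. When all norms are Euclidean, stochastic gradient descent needs $\sO(L\Delta_f\sigma^2\epsilon^{-4})$ oracle calls \cite{GL}. Under mean-squared smoothness, variance reduction lowers this to $\sO(L\Delta_f\sigma\epsilon^{-3}+\sigma^2\epsilon^{-2})$ \cite{SPIDER}. Arjevani et al.\ \cite{ACD} proved that both rates are optimal when $d$ is a large enough power of $1/\epsilon$.

The Euclidean variance is often proportional to $d$. For this reason \cite{XBL} measures steps in $\ell_1$, and gradients and noise in $\ell_\infty$. In these norms it proves the bounds
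\begin{equation}\label{eq:oldupper}
\sO\Big(\frac{L\Delta_f\sigma^2\log d}{\epsilon^4}\Big)\qquad\text{and}\qquad\sO\Big(\frac{L\Delta_f\sigma\log^2d}{\epsilon^3}\Big),
\end{equation}
the second under mean-squared smoothness. It also adapts from \cite{ACD} the lower bounds
\begin{equation}\label{eq:oldlower}
\Omega\Big(\frac{L\Delta_f\sigma^2}{\epsilon^4}\Big)\qquad\text{and}\qquad\Omega\Big(\frac{L\Delta_f\sigma}{\epsilon^3}+\frac{\sigma^2}{\epsilon^2}\Big)
\end{equation}
for zero-respecting algorithms, in dimensions of order $L\Delta_f/\epsilon^2$ and $L\Delta_f/(\sigma\epsilon)$ respectively.

Later work gives high-probability upper bounds in general norms under light tails, for minibatch methods \cite{STR} and for variance-reduced estimators \cite{Luo}. These bounds involve a regularity constant of the dual norm, which is of order $\log d$ for $\ell_\infty$. The estimation bounds of \cite{Luo} pay this constant only once, but they assume sub-Gaussian gradient differences and carry further logarithms in $1/\epsilon$. We know of no lower bound in which $\log d$ multiplies the leading terms of \eqref{eq:oldlower}.

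When $d$ is small compared with $1/\epsilon$, even the exponent of $\epsilon$ has been unclear, and this is so without noise. The $\Omega(\epsilon^{-2})$ bound of Carmon et al.\ \cite{CDHS} for randomized algorithms needs $d$ at least of order $\epsilon^{-4}$. In fixed dimension that bound is known for deterministic algorithms that see no function values \cite{CBS}. It fails for $d=2$ if function values \cite{HZ} or randomization \cite{ZSS} are allowed. We refer to \cite{ZSS} for a recent account.

Our results are as follows; Theorem~\ref{thm:main} is the precise statement.
\begin{itemize}
\item Under mean-squared smoothness, we improve the second bound in \eqref{eq:oldupper} to
\begin{equation}\label{eq:new}
\sO\Big(\Big(\frac{L\Delta_f\sigma}{\epsilon^3}+\frac{\sigma^2}{\epsilon^2}\Big)\log d\Big).
\end{equation}
The proof needs only second moments of individual coordinates.
\item We prove that \eqref{eq:new} and the first bound in \eqref{eq:oldupper} are optimal, logarithm included. This holds for all randomized algorithms in every dimension $d\ge26$, and it is our main contribution.
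\item As a consequence, the Euclidean lower bounds of \cite{ACD} hold in dimension $26$. The $\Omega(\epsilon^{-2})$ bound of \cite{CDHS} holds, for exact values and gradients, in dimension $14$.
\end{itemize}

Several ingredients are borrowed. The algorithm combines the trust-region step of \cite{XBL}, the recursive estimator of \cite{SARAH,SPIDER} and the median device of \cite{NY}. The lower bound uses a chain of gates modeled on \cite{CDHS}, and the Bernoulli noise and rescaling of \cite{ACD}. Hiding a descending path in a landscape that slopes back to the start is the idea behind the planar lower bounds of \cite{Vavasis,BM,HZ}.

We add two constructions. The first is a smooth, bounded sample function that reveals only $\sO(1)$ bits about a hidden coordinate per evaluation. The second is a recursion that reuses the same few coordinates at every scale and loses only a constant factor in total.

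Section~\ref{sec:model} gives the assumptions and the main theorem, and Section~\ref{sec:upper} proves the upper bounds. Section~\ref{sec:hard} constructs the hard instances, which are analyzed in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists what remains open.

\section{Assumptions and main theorem}\label{sec:model}

We work under the assumptions of \cite{XBL}. They are imposed for all $x,x'\in X$.

\begin{assumption}\label{as:var}
$\E[G(x,\zeta)]=\nabla f(x)$ and $\E\|G(x,\zeta)-\nabla f(x)\|_\infty^2\le\sigma^2$.
\end{assumption}
\begin{assumption}\label{as:smooth}
$\|\nabla f(x)-\nabla f(x')\|_\infty\le L\|x-x'\|_1$.
\end{assumption}
\begin{assumption}\label{as:gap}
The given point $x^1\in X$ satisfies $f(x^1)-\inf_Xf\le\Delta_f$.
\end{assumption}
Variance reduction requires a stronger form of Assumption~\ref{as:smooth}.
\begin{assumption}[Mean-squared smoothness]\label{as:mss}
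$G=\nabla F$ and $\E\|\nabla F(x,\zeta)-\nabla F(x',\zeta)\|_\infty^2\le L^2\|x-x'\|_1^2$.
\end{assumption}

An algorithm proceeds in rounds. In each round it submits finitely many points, chosen using the earlier answers and its own randomness. A fresh sample $\zeta$ is then drawn, and $G(x,\zeta)$ is returned at each submitted point $x$. Every submitted point counts as one evaluation. The output need not have been submitted.

Let $\mm_\epsilon$ be the least $N$ such that, for every $X$ and $x^1$, some algorithm with at most $N$ evaluations returns an $\epsilon$-stationary point on all instances satisfying Assumptions~\ref{as:var}--\ref{as:gap}. Define $\bar\mm_\epsilon$ in the same way under Assumptions~\ref{as:var}--\ref{as:mss}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that the following hold whenever $L\Delta_f\ge C_0\epsilon^2$.
\begin{itemize}
\item[(i)] If $d\ge26$ and $\sigma\ge C_0\epsilon$, then
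\[
\mm_\epsilon=\Theta\Big(\frac{L\Delta_f\sigma^2}{\epsilon^4}\log d\Big),\qquad
\bar\mm_\epsilon=\Theta\Big(\Big(\frac{L\Delta_f\sigma}{\epsilon^3}+\frac{\sigma^2}{\epsilon^2}\Big)\log d\Big).
\]
\item[(ii)] If $d\ge14$ and $0\le\sigma\le\epsilon/4$, then $\mm_\epsilon$ and $\bar\mm_\epsilon$ are both $\Theta(L\Delta_f/\epsilon^2)$.
\end{itemize}
The implied constants are absolute. The lower bounds hold with $X=\R^d$ and $G=\nabla F$, even if the oracle also returns $F(x,\zeta)$.
\end{theorem}

\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean norm and $\B(u,\rho)$ for the open Euclidean ball. Logarithms are natural unless a base is shown. The letter $C$ denotes absolute constants that may change from line to line.

A deterministic or random $C^1$ function $\Phi$ is \emph{$\beta$-smooth} if $\E\|\nabla\Phi(x)-\nabla\Phi(x')\|_\infty^2\le\beta^2\|x-x'\|_1^2$ for all $x,x'$. For a deterministic function with locally Lipschitz gradient, it suffices that all second partial derivatives are bounded by $\beta$ almost everywhere.

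Finally, $S$ is the step function equal to $0$ on $(-\infty,0]$, to $3t^2-2t^3$ on $[0,1]$, and to $1$ on $[1,\infty)$. It satisfies $2\min\{S,1-S\}\le S'\le3/2$ and $|S''|\le6$.

\section{A dimension-insensitive method with one logarithm}\label{sec:upper}

We use the method of \cite{XBL} with the $\ell_1$ trust region, which is their Case 2.

\medskip\noindent\textbf{Algorithm 1.}
\begin{description}
\item[Step 1.] Set $\delta\triangleq\epsilon/(10L)$ and $K\triangleq\lceil40L\Delta_f/\epsilon^2\rceil$.
\item[Step 2.] For $t=1,\dots,K$, form an estimate $G^t$ of $\nabla f(x^t)$ and let
\[
x^{t+1}\triangleq\arg\min\big\{\langle G^t,x\rangle+\tfrac L2\|x-x^t\|^2:\ x\in X,\ \|x-x^t\|_1\le\delta\big\}.
\]
\item[Step 3.] Output $\hat x=x^{t+1}$ for $t$ uniform on $\{1,\dots,K\}$.
\end{description}

The next lemma is essentially contained in \cite{XBL}.

\begin{lemma}\label{lem:descent}
Under Assumptions~\ref{as:smooth} and \ref{as:gap}, if $\E\|G^t-\nabla f(x^t)\|_\infty\le\epsilon/4$ for all $t$, then $\hat x$ is $\epsilon$-stationary.
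\end{lemma}
\begin{proof}
Let $s=x^{t+1}-x^t$ and $e_t=\|G^t-\nabla f(x^t)\|_\infty$. The point $x^t\in X$ is interior to the trust region. Hence optimality gives $G^t+Ls+\xi+\nu=0$ with $\nu\in\mathcal N_X(x^{t+1})$ and $\langle\xi,s\rangle=\delta\|\xi\|_\infty$. Since $\langle\nu,s\rangle\ge0$, we obtain
\[
r(x^{t+1})\le2L\delta+e_t+\|\xi\|_\infty,\qquad
f(x^{t+1})\le f(x^t)-\delta\|\xi\|_\infty+\delta e_t+L\delta^2/2.
\]
Eliminating $\|\xi\|_\infty$ and averaging over $t$ yields $\E r(\hat x)\le\Delta_f/(K\delta)+\frac52L\delta+2\max_t\E e_t\le\epsilon$.
\end{proof}

\subsection{Choice of $G^t$}

Let $B$ be the least odd integer with $B\ge\max\{3,\log_2d\}$. We maintain $B$ estimators $V^{t,1},\dots,V^{t,B}$, each with its own fresh samples. If $q$ divides $t-1$, then $V^{t,b}$ is the average of $m_1$ samples of $G(x^t,\zeta)$. Otherwise it is $V^{t-1,b}$ plus the average of $m_2$ samples of $G(x^t,\zeta)-G(x^{t-1},\zeta)$. We let $G^t$ be their coordinatewise median.

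The estimators are not independent, because they share the iterates. A product moment handles this dependence.

\begin{lemma}\label{lem:median}
Suppose that Assumption~\ref{as:var} holds, and also Assumption~\ref{as:mss} if $q>1$. Then
\[
\E\|G^t-\nabla f(x^t)\|_\infty^2\le16v,\qquad v\triangleq\sigma^2/m_1+(q-1)L^2\delta^2/m_2.
\]
\end{lemma}
\begin{proof}
We may assume $v>0$. Fix a coordinate $i$ and let $Z_{t,b}=V^{t,b}_i-\partial_if(x^t)$. Suppose that $q$ does not divide $t-1$. Given the past, the $B$ increments $Z_{t,b}-Z_{t-1,b}$ are independent and centered, with variance at most $L^2\delta^2/m_2$. So for every $a\ge0$,
\[
\E\prod_b(a+Z_{t,b}^2)\le\E\prod_b(a+L^2\delta^2/m_2+Z_{t-1,b}^2).
\]
If $q$ divides $t-1$, the left side is at most $(a+\sigma^2/m_1)^B$. Iterating from $a=v$ gives $\E\prod_b(v+Z_{t,b}^2)\le(2v)^B$.

Let $Z=G^t_i-\partial_if(x^t)$. At least $B/2$ indices $b$ have $|Z_{t,b}|\ge|Z|$, so the product is at least $v^{B/2}|Z|^B$. Thus $\E|Z|^B\le(4v)^{B/2}$. Summing over $i$ and applying Jensen's inequality gives the bound $4d^{2/B}v\le16v$.
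\end{proof}

\subsection{Upper bounds in Theorem~\ref{thm:main}}

In case (ii), take $G^t=G(x^t,\zeta)$ and apply Lemma~\ref{lem:descent}. In case (i), it suffices by Lemmas~\ref{lem:descent} and \ref{lem:median} to have $v\le\epsilon^2/256$.

For $\mm_\epsilon$, take $q=1$ and $m_1=\lceil256\sigma^2/\epsilon^2\rceil$. The cost is $BKm_1$. For $\bar\mm_\epsilon$, take $q=\lceil\sigma/\epsilon\rceil$, $m_1=512q^2$ and $m_2=6q$. The cost is at most
\[
B\big(\lceil K/q\rceil m_1+2Km_2\big)=\sO\big((Kq+q^2)\log d\big).
\]
These are the stated upper bounds.

\begin{remark}
Lemma~\ref{lem:median} uses Assumptions~\ref{as:var} and \ref{as:mss} one coordinate at a time. The upper bounds in (i) therefore remain valid when $\sigma^2$ only bounds the variance of each coordinate. For componentwise sub-Gaussian noise this gives a factor $\log d$, where \eqref{eq:oldupper} gives $\log^2d$ and $\log^{5/2}d$.
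\end{remark}

\section{Construction of the hard instances}\label{sec:hard}

The variable is $x=(\tau,y,w)\in\R\times\R^m\times\R^{nk}$, with $m\le25$. The part $w$ produces the factor $\log d$. The part $(\tau,y)$ lets us reuse $w$ as many times as the gap allows. Throughout this section, expectations are over the sample $\zeta$, with the hidden parameters of the instance held fixed.

\subsection{A chain of hidden coordinates}

The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:noise}
There are an absolute constant $C_\psi\ge1$ and a smooth nondecreasing function $\psi:\R\to[0,C_\psi]$, with $\psi'\ge2$ on $[-1,1]$, for which the following holds. For every $k$ there are laws $P_0,P_1,\dots,P_k$ of a random $C^1$ function $Y$ on $\R^k$ such that, for $1\le\theta\le k$:
\begin{itemize}
\item[(a)] Under $P_\theta$ we have $\E Y(v)=\psi(v_\theta)$, $0\le Y\le C_\psi$ and $\|\nabla Y\|_\infty\le2C_\psi$, and $Y$ is $C$-smooth.
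\item[(b)] For any $K$ points, the joint law of the values and gradients of $Y$ at these points under $P_\theta$ has Kullback--Leibler divergence at most $K$ from their law under $P_0$.
\end{itemize}
\end{lemma}

Write $w=(w_1,\dots,w_n)$ with $w_i\in\R^k$. The hidden parameters $\theta_1,\dots,\theta_n$ are independent and uniform on $\{1,\dots,k\}$. Put $\lambda_0\equiv1$ and
\[
\lambda_i(w)\triangleq S\Big(S(2w_{i,\theta_i}-1)-\sum_{l\ne\theta_i}S(2w_{i,l}-1)\Big).
\]
We say that $w$ \emph{opens gate $i$} if $\lambda_i(w)>0$. Otherwise $\lambda_i$ and $\nabla\lambda_i$ both vanish at $w$. Opening gate $i\ge1$ forces $w_{i,\theta_i}$ to be the unique largest entry of $w_i$. Hence a given $w$ opens gate $i$ for at most one value of $\theta_i$.

With independent $Y_i\sim P_{\theta_i}$, define
\[
H\triangleq\sum_{i=1}^n\lambda_{i-1}\,\psi(w_{i,\theta_i}),\qquad
\hat H\triangleq\sum_{i=1}^n\lambda_{i-1}\,Y_i(w_i),\qquad
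\Lambda\triangleq S\Big(\frac2n\sum_{i=1}^n\lambda_i-1\Big).
\]
The first and second partial derivatives of $\lambda_i$ are bounded by $C$, and those of $\Lambda$ by $C/n$. If $\Lambda(w)>0$, then $w$ opens more than $n/2$ of the gates $1,\dots,n$.

\begin{lemma}\label{lem:chain}
\begin{itemize}
\item[(a)] We have $\E\hat H=H$, $0\le\hat H\le C_\psi n$ and $\|\nabla\hat H\|_\infty\le C$, and $\hat H$ is $C$-smooth.
\item[(b)] Let $\beta\ge0$. If $\|\nabla(\frac12\|\cdot\|^2-H-\beta\Lambda)(w)\|_\infty<1/2$, then $\lambda_i(w)=1$ for all $i$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have $\nabla_{w_i}\hat H=\lambda_{i-1}\nabla Y_i+Y_{i+1}\nabla_{w_i}\lambda_i$, where $Y_{n+1}=0$. All factors are bounded, and all except $\nabla Y_i$ are $C$-Lipschitz for every sample. For the remaining factor,
\[
\E\max_i\|\nabla Y_i(w_i)-\nabla Y_i(w_i')\|_\infty^2\le C\sum_i\|w_i-w_i'\|_1^2\le C\|w-w'\|_1^2.
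\]

(b) The function $H+\beta\Lambda$ is nondecreasing in each $\lambda_i$. In turn, $\lambda_i$ is nondecreasing in $w_{i,\theta_i}$ and nonincreasing in the other entries of $w_i$. For $l\ne\theta_i$, the partial derivative in $w_{i,l}$ is therefore at least $w_{i,l}$, and so $w_{i,l}<1/2$.

Suppose that $\lambda_{i-1}=1$. The partial derivative in $t=w_{i,\theta_i}$ is then at most $t-\psi'(t)$, which is at most $-1$ for $t\le1$. Hence $t>1$ and $\lambda_i=1$. The claim follows by induction on $i$.
\end{proof}

\subsection{Moving wells}

For $u\in\R^m$ and $\rho>0$, let $b_{u,\rho}(y)\triangleq S(2-2\|y-u\|/\rho)$. This function equals $1$ on $\B(u,\rho/2)$ and vanishes outside $\B(u,\rho)$. If $u$ and $\rho$ depend on $\tau$, then $b=b_{u,\rho}$ satisfies
\begin{equation}\label{eq:well}
\|\nabla_yb\|\ge\frac4\rho\min\{b,1-b\},\qquad|\partial_\tau b|\le(\|u'\|+|\rho'|)\,\|\nabla_yb\|.
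\end{equation}
We subtract such wells from a background that rises with slope $1$ in $\tau$. Their total depth grows at rate $2$, so the bottom descends with slope $1$. The next lemma shows that this creates no stationary point.

\begin{lemma}\label{lem:well}
On an interval of $\tau$, let $h=D(\tau)\,b_{\bar u,\bar\rho}(y)+B(\tau)\,b_{u(\tau),\rho(\tau)}(y)$, where
\[
D\ge0,\quad D'\le0,\quad D'+B'=2,\quad B\ge(1+|D'|)\rho,\quad\|u'\|+|\rho'|\le2.
\]
Suppose that $D\equiv0$, or that $D'\equiv0$ and $u\equiv\bar u$, or that $\B(u,\rho)\subseteq\B(\bar u,\bar\rho/2)$ throughout. Then at every point $\|\nabla_yh\|\ge1/10$ or $|1-\partial_\tau h|\ge3/4$.
\end{lemma}
\begin{proof}
Let $b=b_{u,\rho}$. Where $b=0$ we have $1-\partial_\tau h\ge1$. Elsewhere, each of the three alternatives gives
\[
\|\nabla_yh\|\ge B\|\nabla_yb\|,\qquad1-\partial_\tau h=1-2b+|D'|(1-b)-B\,\partial_\tau b.
\]
Suppose that $\|\nabla_yh\|<1/10$. By \eqref{eq:well}, $|B\,\partial_\tau b|\le1/5$, and one of $b$ and $1-b$ is at most $1/(40(1+|D'|))$. In the first case $1-\partial_\tau h\ge3/4$. In the second, $1-\partial_\tau h\le-1+(2+|D'|)(1-b)+1/5\le-3/4$.
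\end{proof}

\subsection{Blocks}

A smooth well of depth $T$ has width at least of order $\sqrt T$, so an algorithm can follow it in long steps. To prevent this, we repeatedly widen the well and freeze its depth. Its flat bottom then looks like the background, and we place a smaller copy of the construction on it.

From now on $R_0$ exceeds a sufficiently large absolute constant. Define
\[
R_j\triangleq R_0^{(7/6)^j},\qquad A_j(\tau)\triangleq3R_{j+2}+2\tau,\qquad T_0\triangleq R_3,
\]
\[
n_{j+1}\triangleq\Big\lfloor\frac{R_{j+4}}{T_j+4R_{j+2}}\Big\rfloor,\qquad T_{j+1}\triangleq n_{j+1}(T_j+4R_{j+2}).
\]
As powers of $R_j$, the numbers $R_{j+2},R_{j+3},R_{j+4}$ have exponents $1.361\ldots$, $1.587\ldots$ and $1.852\ldots$. We have
\begin{equation}\label{eq:scales}
R_{j+3}/2\le T_j\le R_{j+3},\qquad\prod_{j\ge0}(1+4R_{j+2}/T_j)\le2.
\end{equation}

A \emph{block of level $j$} consists of functions $h(\tau,y,w)$ and $g(\tau,w)$, defined for $\tau$ in the \emph{window} $[0,T_j]$, and an \emph{exit} $z$ that is uniform on $\B(0,R_{j+1}/4)$. The window is divided into phases. Within a phase, $s$ denotes $S$ evaluated at the elapsed fraction of that phase.

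\paragraph{Level $0$.} Take a chain of length $n\triangleq\lfloor T_0/(75C_\psi)\rfloor$ and an independent exit $z$. Divide the window into five equal phases, and set
\[
\begin{array}{c|ccccc}
\text{phase}&1&2&3&4&5\\\hline
\chi&s&1&1&1&1-s\\
\mu&0&s&1&1-s&0\\
u&0&0&sz&z&z
\end{array}
\qquad
\begin{aligned}
h&\triangleq A_0(\tau)\,b_{u,R_0}(y)\,\big[1-\mu\,(1-\Lambda(w))\big],\\
g&\triangleq\chi\,H(w).
\end{aligned}
\]
In the \emph{plain} version of the construction, the variable $w$ is absent, $\mu\equiv0$ and $g\equiv0$.

\paragraph{Level $j+1$.} Take $n_{j+1}$ independent blocks $(h_i,g_i,z_i)$ of level $j$, called the sub-blocks. Let $u_1=0$, and draw $u_2,\dots,u_{n_{j+1}+1}$ independently and uniformly from $\B(0,R_{j+2}/4)$. The exit is the last of these points.

The window consists of $n_{j+1}$ stages, and stage $i$ begins at $t_i\triangleq(i-1)(T_j+4R_{j+2})$. Write $A=A_{j+1}(\tau)$ and $D_i\triangleq A_{j+1}(t_i)-R_{j+2}$. Stage $i$ has the following five phases:
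\[
\begin{array}{ll}
\text{shrink:}&h=D_i\,b_{u_i,R_{j+1}}+(A-D_i)\,b_{u_i,\,(1-s)R_{j+1}+sR_j},\\[3pt]
\text{sub-block:}&h=D_i\,b_{u_i,R_{j+1}}+h_i(\tau-t_i-R_{j+2},\,y-u_i,\,w),\\[3pt]
\text{fill:}&h=(1-s)D_i\,b_{u_i,R_{j+1}}+(A-(1-s)D_i)\,b_{u_i+z_i,\,R_j},\\[3pt]
\text{move:}&h=A\,b_{(1-s)(u_i+z_i)+su_{i+1},\,R_j},\\[3pt]
\text{widen:}&h=A\,b_{u_{i+1},\,(1-s)R_j+sR_{j+1}}.
\end{array}
\]
The sub-block phase has length $T_j$, and there $g=g_i(\tau-t_i-R_{j+2},w)$. The other phases have length $R_{j+2}$, and there $g=0$.

\begin{lemma}\label{lem:block}
Every block of level $j$ has the following properties.
\begin{itemize}
\item[(a)] The functions $h$ and $g$ are $C^1$, with $0\le h\le A_j(\tau)$, $0\le g\le T_0$ and $|\partial_\tau g|\le1/10$. We have $h=0$ for $\|y\|\ge R_{j+1}/3$. To first order, $h$ agrees with $A_j(\tau)b_{0,R_j}$ at $\tau=0$ and with $A_j(\tau)b_{z,R_j}$ at $\tau=T_j$, and $g$ vanishes at both ends.
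\item[(b)] We have $\|\nabla h\|_\infty\le CR_j^{3/4}$, and the second partial derivatives of $h$ are bounded by $C$.
\item[(c)] We have $\|\nabla(\tau+\frac12\|w\|^2-h-g)\|_\infty\ge1/50$ at every point.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $j$.

(a) At level $0$, use $|\chi'|\le7.5/T_0$ and $H\le T_0/75$. At level $j+1$, note that $A-D_i=A_j(\tau-t_i-R_{j+2})$. Since $s'=0$ at the ends of each phase, consecutive formulas agree to first order. The support claim follows from $R_{j+1}/4+R_j\le R_{j+1}/3$, which holds for all $j$.

(b) At level $0$ the amplitude is at most $3R_3$. Each differentiation in $\tau$ or $y$ contributes a factor $C/R_0$. One or two differentiations in $w$ contribute a factor $C/n\le C/R_3$. Both bounds follow.

At level $j+1$, outside the sub-block phases, the amplitudes are at most $3R_{j+4}$. The radii and phase lengths are at least $R_j$, and centers and radii change by at most the phase length. So each differentiation contributes a factor $C/R_j$, and we use $R_{j+4}/R_j\le R_{j+1}^{3/4}$ and $R_{j+4}\le R_j^2$. In a sub-block phase, the first term is constant on a neighborhood of the support of the second. Thus the constants do not accumulate over the levels.

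(c) Since $m\le25$, the bound $\|\nabla_yh\|\ge1/10$ implies $\|\nabla_yh\|_\infty\ge1/50$. At level $0$, Lemma~\ref{lem:well} applies to $A_0b_{u,R_0}$. Together with $|\partial_\tau g|\le1/10$, this settles phases 1 and 5 and the plain version. In phases 2--4 we have $\chi=1$. If the gradient in $w$ has $\ell_\infty$-norm below $1/2$, then $\Lambda(w)=1$ by Lemma~\ref{lem:chain}(b). The derivatives of $h$ in $(\tau,y)$ are then those of $A_0b_{u,R_0}$, and Lemma~\ref{lem:well} applies again.

At level $j+1$, consider first a sub-block phase. On $\B(u_i,R_{j+1}/2)$ the gradient is that of the sub-block. Elsewhere the derivative in $\tau$ is $1-\partial_\tau g\ge9/10$. In the other four phases we apply Lemma~\ref{lem:well}. Its hypotheses are immediate, except for $B\ge(1+|D'|)\rho$ in the fill phase. There $B\ge2T_j\ge R_{j+3}$, while
\[
(1+|D'|)R_j\le(1+4.5R_{j+4}/R_{j+2})R_j\le CR_j^{3/2}\le R_{j+3}.\qedhere
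\]
\end{proof}

\subsection{The objective and its oracle}\label{sec:objective}

Let $T\ge4T_0$, and let $J\ge1$ be the largest integer with $T_{J-1}+4R_{J+1}\le T/2$. We take a block of level $J$ but shorten it: its number of stages is the largest $n'\le n_J$ for which its length $T'$ is at most $T/2$. Our statements about blocks apply to it, because their proofs use only upper bounds on its number of stages.

We have $T'\ge T/4$. This is clear if $n'<n_J$. Otherwise it follows from $2T_J\ge T_J+4R_{J+2}>T/2$.

Put $\ell=R_{J+2}$. Let $A=A_J$ on $[-\ell,\infty)$, continued to the left by $A'(\tau)=(2+\tau+\ell)_+$. Extend $g$ by zero outside $[0,T']$, and extend $h$ as follows:
\[
h\triangleq\begin{cases}
A(\tau)\,b_{0,R_{J+1}},&\tau\le-\ell,\\
A(\tau)\,b_{0,\,(1-s)R_{J+1}+sR_J},&-\ell\le\tau\le0,\\
\tilde A(\tau)\,b_{z,R_J},&\tau\ge T'.
\end{cases}
\]
Here $s=S(1+\tau/\ell)$, $\tilde A(T')=A(T')$ and $\tilde A'(\tau)=(2-\tau+T')_+$. The objective is
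\begin{equation}\label{eq:f}
f\triangleq A(\tau)-\tau+\tfrac12\big(\|y\|-R_{J+1}/3\big)_+^2+\tfrac12\|w\|^2-h-g.
\end{equation}

\begin{lemma}\label{lem:f}
We have $f(0)-\inf f\le T$. Moreover, $\|\nabla f\|_\infty\ge1/50$ unless $\tau>T'$ and $y\in\B(z,R_J)$.
\end{lemma}
\begin{proof}
We have $f(0)=0$. For $\tau\le T'$, the bound $h\le A$ gives $f\ge-T'-T_0$. For $\tau>T'$, the bound $\tilde A\le A(T')+2$ gives $f\ge-T'-2$. This proves the first claim. For the second, there are four ranges of $\tau$.
\begin{itemize}
\item Let $\tau\le-\ell$. If $\|y\|\le R_{J+1}/2$, then $\partial_\tau f=-1$. Otherwise the radial derivative in $y$ is at least $R_{J+1}/6$.
\item Let $-\ell\le\tau\le0$. Both terms of $\nabla_yf$ point outward, so $\|\nabla_yf\|\ge\|\nabla_yh\|$ and Lemma~\ref{lem:well} applies.
\item Let $0\le\tau\le T'$. If $\|y\|\le R_{J+1}/3$, use Lemma~\ref{lem:block}(c). Otherwise $\partial_\tau f\ge9/10$.
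\item Let $\tau>T'$ and $y\notin\B(z,R_J)$. Then $\partial_\tau f=1$.\qedhere
\end{itemize}
\end{proof}

The oracle will show each hidden part of $f$ only occasionally. Higher levels have steeper walls, so they must be shown more often to keep the variance bounded. We therefore split $h$ by level.

Extend the function $h$ of each level-$j$ block beyond its window by the two wells named in Lemma~\ref{lem:block}(a). Multiply the result by $S(1-\operatorname{dist}(\tau,\text{window})/R_j)$. For $0\le j\le J$, let $h^{[j]}$ be the sum of these functions over all level-$j$ blocks, each translated to its position in the construction. Put $h^{[-1]}\triangleq0$, and let $h^{[J+1]}$ be the function $h$ in \eqref{eq:f}.

Fix $p\in(0,1]$. A sample $\zeta$ consists of a uniform variable $U\in[0,1]$ and an independent draw of $\hat H$ for each level-$0$ block. Let
\[
p_j\triangleq\min\{1,pR_j^{12/7}\},\qquad M_j\triangleq\frac{\mathbf 1\{U\le p_j\}}{p_j},\qquad M\triangleq\frac{\mathbf 1\{U\le p\}}p.
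\]
Let $\hat g$ be obtained from $g$ by replacing each $H$ with $M\hat H$. Define
\begin{equation}\label{eq:F}
\hat h_j\triangleq\sum_{l=0}^jM_l\big(h^{[l]}-h^{[l-1]}\big),\qquad F\triangleq f+(h-\hat h_{J+1})+(g-\hat g).
\end{equation}
In the plain version with $p=1$, we have $F=f$.

\begin{lemma}\label{lem:oracle}
We have $\E F=f$, $\E\nabla F=\nabla f$ and $\E\|\nabla F-\nabla f\|_\infty^2\le C/p$. The function $f$ is $C$-smooth, and $F$ is $Cp^{-1/2}$-smooth.
\end{lemma}
\begin{proof}
Unbiasedness follows from $\E M=\E M_l=1$ and Lemma~\ref{lem:chain}(a).

The windows of the level-$j$ blocks remain disjoint when enlarged by $R_j$ at both ends. On the added intervals the amplitude is at most $3R_{j+3}$, and each differentiation contributes a factor $C/R_j$. So $h^{[j]}$ satisfies the bounds of Lemma~\ref{lem:block}(b). The same holds for $j=J+1$ by the explicit formulas above.

Since $\operatorname{Var}M_j\le1/(pR_j^{12/7})$, Minkowski's inequality gives
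\[
\big(\E\|\nabla(h-\hat h_{J+1})\|_\infty^2\big)^{1/2}\le Cp^{-1/2}\sum_jR_j^{3/4-6/7}\le Cp^{-1/2}.
\]
In the same way, $h-\hat h_{J+1}$ is smooth with constant $Cp^{-1/2}\sum_jR_j^{-6/7}\le Cp^{-1/2}$.

Finally, $|\chi'|$ and $|\chi''|$ are at most $C/n$. By Lemma~\ref{lem:chain}(a), each function $\chi\hat H$ has bounded gradient and is $C$-smooth. These functions have disjoint supports in $\tau$, so their sum has the same properties, as one sees by cutting a segment at the ends of the windows. It remains to note that $M$ is independent of them and $\E M^2=1/p$.
\end{proof}

\section{Lower complexity analysis}\label{sec:lower}

In this section, probabilities include the hidden parameters. We number the points in order of submission, in an order chosen by the algorithm within each round. A point is \emph{$q$-active} if the variable $U$ of its round is at most $q$. We reveal $U$ after each round, which can only help the algorithm. Points are chosen before $U$ is drawn, so the expected number of $q$-active points among the first $N$ is at most $Nq$.

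We also use a standard consequence of the data processing inequality. For laws $\Prob,\Prob'$ and any event $\mathcal A$,
\begin{equation}\label{eq:kl}
\Prob(\mathcal A)\,\log\frac1{\Prob'(\mathcal A)}\le\mathrm{KL}(\Prob\,\|\,\Prob')+\log2.
\end{equation}

\subsection{Key lemmas}

The first lemma says that a typical gate costs order $(\log k)/p$ evaluations.

\begin{lemma}\label{lem:gates}
Let $0<p\le q\le1$ and $N=10^{-4}n(\log k)/p$. Suppose that $nNq\le\sqrt k$ and that $k$ exceeds a suitable absolute constant. Consider an algorithm that receives the values and gradients of a fresh $\hat H$ in the rounds with $U\le p$, and only $U$ in the other rounds. With probability at least $9/10$, the $q$-active points among its first $N$ points open fewer than $n/2$ of the gates $1,\dots,n$ in total.
\end{lemma}
\begin{proof}
Let $\iota_i$ be the index of the first $q$-active point that opens gate $i$, and put $\iota_0=1$. Let $Q_i$ be the number of $p$-active points of index below $\iota_i$ that open gate $i-1$. We claim that for $i\ge1$ and $a\ge0$,
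\begin{equation}\label{eq:onegate}
\Prob(\iota_i\le N,\ Q_i=0)\le\frac{Nq}k,\qquad\Prob(\iota_i\le N,\ Q_i\le a)\le\frac{2(a+\log2)}{\log k}.
\end{equation}

To prove this, modify the experiment in two ways. Compute the answers with $\lambda_i$ replaced by $0$. Also stop, without answering, at the first round that brings the number of $p$-active points opening gate $i-1$ above $a$. Let $\mathcal A$ be the event that one of the first $N$ submitted points, including those of the final round, is $q$-active and opens gate $i$. If $\iota_i\le N$ and $Q_i\le a$ in the original experiment, then the two experiments agree until point $\iota_i$ is submitted. Hence $\mathcal A$ occurs.

The modified answers depend on $\theta_i$ only through at most $a$ evaluations of $Y_i$ and its gradient. Let $\Prob'$ be the law obtained by drawing $Y_i$ from $P_0$ instead. By Lemma~\ref{lem:noise}(b) and the chain rule, the divergence between the two joint laws of the parameters and the transcript is at most $a$. Under $\Prob'$ the transcript is independent of $\theta_i$, so $\Prob'(\mathcal A)\le Nq/k\le k^{-1/2}$. For $a=0$ the two laws coincide. For general $a$ we apply \eqref{eq:kl}. This proves \eqref{eq:onegate}.

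Let $I=\{i\ge1:\iota_i\le N\}$. Let $\mathcal G$ be the event that $Q_i\ge1$ for all $i\in I$. By \eqref{eq:onegate}, $\mathcal G$ fails with probability at most $nNq/k\le k^{-1/2}$. The points counted by $Q_i$ have indices in $[\iota_{i-1},\iota_i)$. So on $\mathcal G$ the set $I$ is an initial segment, along which $\iota_i$ increases. Consequently $\sum_{i\in I}Q_i$ is at most the number of $p$-active points among the first $N$. With $a=10^{-2}\log k$, we get
\[
\E\big[|I|\,\mathbf 1_{\mathcal G}\big]\le n\,\frac{2(a+\log2)}{\log k}+\frac{Np}a=n\Big(0.03+\frac{2\log2}{\log k}\Big).
\]
Markov's inequality gives $\Prob(|I|\ge n/2)\le1/10$ for large $k$.
\end{proof}

We next show that the costs of the sub-blocks add up. In the \emph{game} of a level-$j$ block, the algorithm submits points with $\tau$ in the window of that block. It receives $U$ and the values and gradients of $\hat h_j$ and $\hat g$. On the window, these involve only the block itself.

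We define the \emph{tail} of a block, and its \emph{censored} answers, as follows. The answers for $\hat g$ are never changed.
\begin{itemize}
\item For $j\ge1$, the tail consists of the points of the last move and widen phases at which $h>0$. Censoring replaces $\hat h_j$ by $0$ in these two phases.
\item For $j=0$, the tail consists of the points with $\Lambda(w)>0$, and the points of phases 4 and 5 with $y\in\B(z,R_0)$. Censoring replaces $\hat h_0$ by $M_0A_0(1-\mu)b_{0,R_0}$ in phases 1 and 2, and by $0$ afterwards.
\item For a plain block of level $0$, every point is in the tail, and censoring replaces $\hat h_0$ by $0$.
\end{itemize}
A point \emph{hits} the block if it lies in the tail and is $p_j$-active. Note that $\hat h_j\equiv0$ when $U>p_j$. The definitions therefore give the following property.
\begin{quote}
$(*)$ The censored answers do not depend on the exit. They equal the true answers at every point that does not hit the block.
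\end{quote}
In particular, the index $\iota\in\{1,2,\dots,\infty\}$ of the first hit is the same for true and censored answers.

We now fix the parameters. In the plain version, let $N_0\triangleq1/(8p_0)$. Otherwise let $R_0=k^{1/20}$ and $N_0\triangleq10^{-4}n(\log k)/p$. Put $N_{j+1}\triangleq n_{j+1}N_j$, and $N'\triangleq n'N_{J-1}$ for the shortened block. We take $m=25$, except that $m=13$ is allowed in the plain version with $p=1$.

The probability of a lucky guess at level $j+1$ will be bounded by
\[
\eta_j\triangleq n_{j+1}N_{j+1}\,p_{j+1}\,(8R_j/R_{j+1})^m.
\]
In both versions $N_jp\le T_j\log R_0$. Also $n_{j+1}T_{j+1}\le2R_{j+4}^2/R_{j+3}\le2R_j^{2.12}$. The ratio $p_{j+1}/p$ is at most $R_j^2$, and it equals $1$ if $p=1$. Since $R_j/R_{j+1}=R_j^{-1/6}$, both choices of $m$ give $\eta_j\le CR_j^{-0.04}\log R_0$. For large $R_0$ we therefore have
\begin{equation}\label{eq:eta}
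\sum_{j\ge0}\eta_j\le1/50.
\end{equation}

\begin{lemma}\label{lem:hit}
In the game of a level-$j$ block, every algorithm satisfies $\E\min\{\iota,N_j\}\ge\frac34N_j$. The same holds for the shortened block, with $N'$ in place of $N_J$.
\end{lemma}
\begin{proof}
We prove the bound with the constant $\kappa_j\triangleq7/8-\sum_{l<j}\eta_l$, which suffices by \eqref{eq:eta}.

\emph{Level $0$.} It is enough to show that $\Prob(\iota\le N_0)\le1/8$. In the plain version this probability is at most $N_0p_0=1/8$. In the other version, use the censored answers, which depend on the chain only through $M\hat H$. We have $nN_0p_0\le R_0^6\log k\le\sqrt k$, so Lemma~\ref{lem:gates} applies with $q=p_0$. It bounds by $1/10$ the probability of a hit with $\Lambda>0$ among the first $N_0$ points. The run is independent of $z$, so a hit of the other kind has probability at most $N_0p_0(4R_0/R_1)^m\le\eta_0\le1/50$.

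\emph{From level $j$ to level $j+1$.} For each stage $i$, define \emph{run $i$}. It uses the same randomness as the true run, with two changes in the answers. First, sub-block $i$ is censored. Second, $\hat h_{j+1}$ is replaced by $M_{j+1}(1-s)D_ib_{u_i,R_{j+1}}$ in the fill phase of stage $i$, and by $0$ in all later phases.

On the window of sub-block $i$ we have $\hat h_{j+1}=M_{j+1}D_ib_{u_i,R_{j+1}}+\hat h_j$. Outside that window, the answers of run $i$ do not involve sub-block $i$. So run $i$ can be simulated in the censored game of that sub-block. Let $\iota_i$ be the hitting index of this simulation; it counts only points in the window of sub-block $i$. By induction,
\begin{equation}\label{eq:ih}
\E\min\{\iota_i,N_j\}\ge\kappa_jN_j.
\end{equation}

For $\tau$ after the window of sub-block $i$, the second change affects only points with $y$ in a single ball $\B_\tau$, given as follows.
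\begin{itemize}
\item In the fill phase of stage $i$, it is $\B(u_i+z_i,R_j)$.
\item In the move phase of a stage $l\ge i$, it is $\B((1-s)(u_l+z_l)+su_{l+1},R_j)$.
\item In every other phase, it is $\B(u_l,R_{j+1})$ for some $l>i$.
\end{itemize}
By $(*)$, run $i$ is independent of all $z_l$ with $l\ge i$ and all $u_l$ with $l>i$. In the first two cases, the center of $\B_\tau$ has a summand that is independent of the run and of the other summands, and is uniform on a ball of radius at least $R_{j+1}/8$. In the third case, the center is uniform on a ball of radius $R_{j+2}/4$. So, given run $i$, each of its points has $y\in\B_\tau$ with probability at most $(8R_j/R_{j+1})^m$.

Let $\mathcal E$ be the event that, for some $i$, one of the first $N_{j+1}$ points of run $i$ is $p_{j+1}$-active and has $y\in\B_\tau$. A union bound gives $\Prob(\mathcal E)\le\eta_j$.

Suppose that $\mathcal E$ fails and that $\iota\le N_{j+1}$ in the true run. Fix $i$. Consider the first point of the true run that either hits sub-block $i$, or is $p_{j+1}$-active with $y\in\B_\tau$. Point $\iota$ is of the second kind, so this first point has index at most $\iota$. The true run and run $i$ agree until it is submitted. Since $\mathcal E$ fails, it must hit sub-block $i$.

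Thus, for every $i$, at least $\iota_i$ of the first $\iota$ points lie in the window of sub-block $i$. These windows are disjoint, so $\iota\ge\sum_i\iota_i$. It follows that, off $\mathcal E$,
\[
\min\{\iota,N_{j+1}\}\ge\sum_i\min\{\iota_i,N_j\};
\]
for $\iota>N_{j+1}$ this inequality is trivial. The right side never exceeds $N_{j+1}$. Taking expectations and using \eqref{eq:ih}, we get $\E\min\{\iota,N_{j+1}\}\ge(\kappa_j-\eta_j)N_{j+1}$. The argument is unchanged if there are fewer stages.
\end{proof}

\subsection{Lower bounds in Theorem~\ref{thm:main}}

We first state the result in normalized form.

\begin{proposition}\label{prop}
There are absolute constants $c_1,C_1>0$ such that, for all $d\ge26$, $T\ge C_1$ and $p\in(0,1]$, some distribution over instances $f=\E F$ on $\R^d$ has the following properties.
\begin{itemize}
\item[(a)] Every instance satisfies $f(0)-\inf f\le T$, $\E\nabla F=\nabla f$ and $\E\|\nabla F-\nabla f\|_\infty^2\le C_1^2/p$. Moreover, $f$ is $C_1$-smooth and $F$ is $C_1p^{-1/2}$-smooth.
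\item[(b)] Every algorithm with at most $c_1T(\log d)/p$ evaluations of $(F,\nabla F)$ has $\E\|\nabla f(\hat x)\|_\infty\ge1/100$.
\end{itemize}
For $d\ge14$ the same holds with $F=f$, and with $c_1T$ evaluations in (b).
\end{proposition}
\begin{proof}
Consider first the instance \eqref{eq:f}--\eqref{eq:F}. It satisfies (a) by Lemmas~\ref{lem:f} and \ref{lem:oracle}.

Suppose that an algorithm makes at most $N'/4$ evaluations. Run it with the outermost block censored, and with $\hat h_{J+1}$ replaced by $0$ for $\tau>T'$. This run is independent of $z$, and it can be simulated in the censored game of the outermost block. It agrees with the true run unless one of two events occurs.
\begin{itemize}
\item A point hits the outermost block. By Lemma~\ref{lem:hit}, $\frac34\le1-\frac34\Prob(\iota\le N'/4)$, so this has probability at most $1/3$.
\item A $p_{J+1}$-active point has $\tau>T'$ and $y\in\B(z,R_J)$. This has probability at most $\eta_J\le1/50$.
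\end{itemize}
The output of the modified run has $y\in\B(z,R_J)$ with probability at most $(4R_J/R_{J+1})^m\le1/50$. By Lemma~\ref{lem:f}, the true output therefore satisfies $\|\nabla f(\hat x)\|_\infty\ge1/50$ with probability at least $1/2$. By \eqref{eq:scales},
\begin{equation}\label{eq:count}
N'\ge\frac{N_0T'}{2T_0}\ge\frac{N_0T}{8T_0}.
\end{equation}

It remains to fit the construction into $\R^d$. Let $d_1$ be a large absolute constant and $k=\lfloor\sqrt d\rfloor$. The instance will not depend on any unused coordinates.

\emph{Case 1: $26\le d<d_1$.} Use the plain version, with $m=25$ and with $R_0$ an absolute constant. Then $N_0\ge1/(8R_0^2p)$ and $\log d$ is bounded, so \eqref{eq:count} gives (b). The last claim of the proposition follows in the same way, with $m=13$ and $p=1$.

\emph{Case 2: $d\ge d_1$ and $T>k^{1/5}$.} Use the version with chains, with $R_0=k^{1/20}$. Then $T>R_0^4\ge4T_0$, and the number of variables is $26+nk\le26+k^{1.1}\le d$. Since $N_0/T_0$ is of order $(\log d)/p$, \eqref{eq:count} gives (b).

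\emph{Case 3: $d\ge d_1$ and $T\le k^{1/5}$.} Here one chain suffices. Take $n=\lfloor T/C_\psi\rfloor$ and $F=\frac12\|w\|^2-M\hat H$. Lemma~\ref{lem:chain}(a) gives (a), and Lemma~\ref{lem:gates} applies with $q=p$.

With $N$ as in that lemma, consider an algorithm with at most $N/2$ evaluations. Let it then submit its output in $\lceil1/p\rceil\le N/2$ further rounds. Independently of the output, one of these rounds has $U\le p$ with probability at least $1/2$. Hence the output opens all gates with probability at most $1/5$. Lemma~\ref{lem:chain}(b) now gives (b).
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
Take $x^1=0$ and $\alpha=200\epsilon$. Replace the instance $F$ of Proposition~\ref{prop} by $\alpha\varrho F(\cdot/\varrho)$, and set $T=\Delta_f/(\alpha\varrho)$. The gap is then at most $\Delta_f$. Within the budget of the proposition, every algorithm has $\E r(\hat x)\ge2\epsilon$ on some instance.

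For (ii), use $F=f$ and $\varrho=C_1\alpha/L$. Then $T$ is of order $L\Delta_f/\epsilon^2$, and $T\ge C_1$ if $C_0$ is large.

For (i), take $p=(C_1\alpha/\sigma)^2\le1$, so that Assumption~\ref{as:var} holds. The same $\varrho$ gives the bound on $\mm_\epsilon$. For $\bar\mm_\epsilon$, take $\varrho=C_1\alpha/(L\sqrt p)$, so that Assumption~\ref{as:mss} holds. Now $T$ is of order $L\Delta_f/(\sigma\epsilon)$. If $T\ge C_1$, we obtain $\bar\mm_\epsilon=\Omega(L\Delta_f\sigma\epsilon^{-3}\log d)$. If $T<C_1$, then $L\Delta_f\sigma\epsilon^{-3}=\sO(\sigma^2\epsilon^{-2})$. In both cases it remains to show that $\bar\mm_\epsilon=\Omega(\sigma^2\epsilon^{-2}\log d)$.

For this, let $\theta$ be uniform on $\{1,\dots,d\}$, and put $p=72\epsilon^2/\sigma^2$. Define
\[
F(x,\zeta)=\tfrac L2\|x\|^2-6\epsilon M\langle\xi,x\rangle,
\]
where $\xi$ is uniform on $\{\xi\in\{\pm1\}^d:\xi_\theta=1\}$. Assumptions~\ref{as:var}--\ref{as:mss} hold, and $\nabla f(x)=Lx-6\epsilon e_\theta$, where $e_\theta$ is the coordinate vector. A given $x$ satisfies $\|\nabla f(x)\|_\infty<3\epsilon$ for at most one value of $\theta$.

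Compare this experiment with the one in which $\xi$ is uniform on $\{\pm1\}^d$. Over $N$ rounds the divergence is at most $Np\log2$. If $Np\le\frac14\log d$, then \eqref{eq:kl} and $d\ge26$ give
\[
\Prob\big(\|\nabla f(\hat x)\|_\infty<3\epsilon\big)\le\frac{(Np+1)\log2}{\log d}\le\frac12.
\]
Thus $\E r(\hat x)\ge3\epsilon/2$, which completes the proof.
\end{proof}

\begin{corollary}
Replace all norms in the residual and in Assumptions~\ref{as:var}--\ref{as:mss} by the Euclidean norm. Let $X=\R^d$ and $L\Delta_f\ge C\epsilon^2$.
\begin{itemize}
\item[(a)] For $d\ge14$, every randomized algorithm with exact values and gradients needs $\Omega(L\Delta_f\epsilon^{-2})$ evaluations to find an $\epsilon$-stationary point.
\item[(b)] For $d\ge26$ and $\sigma\ge C\epsilon$, the two lower bounds \eqref{eq:oldlower} hold for all randomized algorithms, the second under mean-squared smoothness.
\end{itemize}
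\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} in dimension $14$ or $26$, where the $\ell_1$, $\ell_2$ and $\ell_\infty$ norms differ by absolute factors. Then add unused coordinates.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined the oracle complexity of \eqref{eq:problem} in the $\ell_1/\ell_\infty$ setting, with and without mean-squared smoothness, in every dimension $d\ge26$. When the noise exceeds a constant multiple of the target accuracy, the dimension costs exactly one factor $\log d$. When $\sigma\le\epsilon/4$, it costs nothing.

Several questions remain open. We have not located the transition inside the range $\epsilon/4<\sigma<C_0\epsilon$. The thresholds $14$ and $26$ are not optimized, and the constants in the lower bounds are very poor. Some threshold is necessary in the noiseless case, because of the planar algorithms of \cite{HZ,ZSS}, but we do not know the least one. Finally, our lower bounds use second-moment noise and a fresh sample in each round. We do not claim them for sub-Gaussian oracles, or for algorithms that may return to an old sample.

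\appendix
\section{Proof of Lemma~\ref{lem:noise}}\label{app}

The construction uses the Poisson representation of max-stable processes \cite{BR}, with the maximum smoothed as in \cite{MA}.

Let $\nu_0$ be the product of the measure $e^{-\gamma}d\gamma$ on $\R$ and the uniform law on $\{\pm1\}^k$. For $1\le\theta\le k$, let $\nu_\theta\triangleq2\cdot\mathbf 1\{\xi_\theta=1\}\,\nu_0$. Under $P_\theta$, for $0\le\theta\le k$, let $(\gamma_a,\xi_a)_a$ be a Poisson process with intensity $\nu_\theta$. Give each atom the score
\[
s_a(v)\triangleq\gamma_a+\langle\xi_a,v\rangle-\sum_{l=1}^k\log\cosh v_l.
\]
On any bounded set of $v$, only finitely many scores ever exceed $-1$. Integrating first in $\gamma$ and then in $\xi$ gives, for all $t\in\R$ and $\theta\ge1$,
\begin{equation}\label{eq:poisson}
\nu_0\{s(v)>t\}=e^{-t},\qquad\nu_\theta\{s(v)>t\}=\frac{e^{v_\theta}}{\cosh v_\theta}\,e^{-t}=(1+\tanh v_\theta)\,e^{-t}.
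\end{equation}

Define
\[
\Gamma(s)\triangleq\max\Big\{\sum_a\big(\pi_as_a-\tfrac12\pi_a^2\big):\ \pi\ge0,\ \sum_a\pi_a\le1\Big\},\qquad Y(v)\triangleq C_\psi\big(1-e^{-\Gamma(s(v))}\big).
\]
The maximizer $\pi=\nabla\Gamma(s)$ is the Euclidean projection of $s$ onto the feasible set. It has $\pi_a=0$ whenever $s_a\le0$. Both $\Gamma$ and $\pi$ are determined by the positive scores. Thus $Y$ is $C^1$, with
\[
\nabla Y(v)=C_\psi e^{-\Gamma}\sum_a\pi_a(\xi_a-\tanh v),
\]
where $\tanh$ acts coordinatewise. Since $\Gamma\ge0$, this gives $0\le Y\le C_\psi$ and $\|\nabla Y\|_\infty\le2C_\psi$.

\emph{The mean.} By \eqref{eq:poisson}, the number of positive scores at $v$ is Poisson with mean $1+\tanh v_\theta$. Given their number, they are independent standard exponential variables. Let $\beta_j$ be the mean of $1-e^{-\Gamma}$ when there are $j$ of them. Then $0=\beta_0<\beta_1\le\beta_2\le\dots\le1$. The smooth function $\Phi(t)\triangleq\sum_je^{-t}t^j\beta_j/j!$ satisfies
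\[
\Phi'(t)=\sum_je^{-t}\frac{t^j}{j!}(\beta_{j+1}-\beta_j)\ge e^{-2}\beta_1\qquad(0\le t\le2).
\]
So $\E Y(v)=\psi(v_\theta)$ for the increasing function $\psi(t)\triangleq C_\psi\Phi(1+\tanh t)$. A large enough absolute constant $C_\psi$ makes $\psi'\ge2$ on $[-1,1]$.

\emph{Smoothness.} Along the segment $v(t)=v+t(v'-v)$ we have $|\dot s_a|\le2\|v'-v\|_1$. Let $Z(t)$ be the number of nonnegative scores at $v(t)$. Near $t$, only these scores affect $\pi$. Projections are nonexpansive, so for almost every $t$,
\[
\|\dot\pi\|_1\le\sqrt{Z(t)}\,\|\dot\pi\|\le2Z(t)\|v'-v\|_1.
\]
It follows that
\[
\|\nabla Y(v')-\nabla Y(v)\|_\infty\le C\|v'-v\|_1\int_0^1(1+Z(t))\,dt.
\]
Each $Z(t)$ is Poisson with mean at most $2$. Minkowski's inequality shows that $Y$ is $C$-smooth, which completes (a).

\emph{Information.} The values and gradients at $v^1,\dots,v^K$ are determined by the atoms in the set $\mathcal R\triangleq\bigcup_i\{s(v^i)>0\}$. By \eqref{eq:poisson}, $\nu_0(\mathcal R)\le K$. The divergence between the two Poisson processes restricted to $\mathcal R$ is
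\[
\int_{\mathcal R}\log\frac{d\nu_\theta}{d\nu_0}\,d\nu_\theta-\nu_\theta(\mathcal R)+\nu_0(\mathcal R)=(\log2-1)\,\nu_\theta(\mathcal R)+\nu_0(\mathcal R)\le K.
\]
The data processing inequality gives (b).\qed

\end{document}
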